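\documentclass[11pt]{amsart}
\usepackage[english]{babel}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{prop}[thm]{PROPOSITION}
\newtheorem{lemma}[thm]{LEMMA}
\newtheorem{cor}[thm]{COROLLARY}
\theoremstyle{remark}
\newtheorem{remark}[thm]{REMARK}
\newtheorem{example}[thm]{EXAMPLE}
\numberwithin{equation}{section}

\newcommand{\ee}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\ef}{\mathcal{F}}
\newcommand{\lo}{\mathcal{O}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ind}[1]{1_{\{#1\}}}

\begin{document}

\title{Optimal stopping by logarithmically many linear problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the value function of an optimal stopping problem with a payoff in $[0,1]$ can be found with uniform error $(3/4)^k$ by solving $k$ linear problems. The rate does not depend on the process, the state space, the horizon, the discount rate or the regularity of the payoff. In continuous time it holds for every bounded measurable payoff, and for penalized equations it holds uniformly in the penalty parameter. A second scheme solves zero-sum stopping games with error $(4/5)^k$ after $4k$ linear problems. As a consequence, stopping problems and stopping games for an arbitrary finite Markov chain, reversible or not, can be solved to high accuracy in nearly linear time.
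\end{abstract}

\maketitle

\section{Introduction}

The value of an optimal stopping problem is given by the smallest supermartingale that dominates the payoff, however irregular the payoff may be (Mertens \cite{mertens}, El Karoui \cite{elkaroui}). Much less is known about the effort needed to find it. The classical routes are the variational inequalities of Bensoussan and Lions \cite{BL}, the Markov chain approximations of Kushner and Dupuis \cite{KD}, and the penalty method of Robin \cite{robin} and Stettner and Zabczyk \cite{SZ}. Each of them leads to a nonlinear equation, which is then solved through a sequence of linear problems in which no decision has to be made. Palczewski and Stettner \cite{PS} extended the penalty method to Feller processes and payoffs that jump at the boundary of an open set. They proved convergence of the penalized functions under continuity assumptions on the process and regularity assumptions on the boundary. No rate is available in that generality. Moreover, with discount rate $\alpha$ and penalty parameter $\beta$, each penalized function is the fixed point of a contraction with modulus $\beta/(\alpha+\beta)$, so the iteration slows down as the approximation improves. In this paper we ask how many linear problems are really needed.

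Let $P$ be a sub-Markov kernel on a measurable space $E$ and $(X_n)$ the corresponding chain. Discounting is represented by killing, and all functions vanish at the cemetery state. We consider three classes of problems.
\begin{enumerate}
\item Maximization over stopping times $\tau$ of
\begin{equation}\label{eq:J1}
J(x,\tau)=\ee^x\Big\{\sum_{n<\tau}f(X_n)+G(X_\tau)\Big\}.
\end{equation}
\item The zero-sum stopping game of Dynkin \cite{dynkin}, in which one player chooses $\tau$ to maximize and the other chooses $\sigma$ to minimize
\begin{equation}\label{eq:J2}
J(x,\tau,\sigma)=\ee^x\Big\{\sum_{n<\tau\wedge\sigma}f(X_n)+\ind{\tau\le\sigma}G(X_\tau)+\ind{\sigma<\tau}H(X_\sigma)\Big\},\qquad G\le H.
\end{equation}
\item Stopping in continuous time. The main example is the functional of \cite{PS},
\begin{equation}\label{eq:J3}
\begin{aligned}
J(s,x,\tau)=\ee^x\Big\{&\int_0^{\tau\wedge\tau_\lo}e^{-\alpha t}f(s+t,X(t))\,dt+\ind{\tau<\tau_\lo}e^{-\alpha\tau}G(s+\tau,X(\tau))\\
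&+\ind{\tau\ge\tau_\lo}e^{-\alpha\tau_\lo}H(s+\tau_\lo,X(\tau_\lo))\Big\},
\end{aligned}
\end{equation}
where $(X(t))$ is a standard Markov process, $\tau_\lo$ is its exit time from an open set $\lo$, and $\alpha>0$. Here $f,G,H$ are only assumed to be bounded and Borel.
\end{enumerate}

Earlier bounds on the number of linear problems depend on the size of the model, on the discount, or polynomially on the accuracy. For a chain with $n$ states, policy iteration, also known as the active set or semismooth Newton method, ends after $O(n)$ linear systems for \eqref{eq:J1} and $O(n^2)$ for \eqref{eq:J2}; see \cite{chandra,HIK,BMZ}. The first of these bounds is attained even at a fixed accuracy (Example \ref{ex:howard}). Multigrid methods use the geometry of a particular discretization; see \cite{GK} for a survey. Standard interior point methods need of order $\sqrt n$ linear systems, up to logarithmic factors. Vladu \cite{vladu} reduced this to $n^{1/3}$ for symmetric matrices, that is, for reversible chains. Also in the reversible case, Chen, Peng and Wang \cite{CPW} obtained a nearly linear running time by a recursive construction based on graph sparsification. The only earlier rate known to us that is uniform over all processes is due to Chen and Goldberg \cite{CG}. Their expansion in expectations of pathwise maxima has error $1/k$ after $k$ terms, and they show that this order is exact for it.

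We prove that the number of linear problems can be made logarithmic in the accuracy and independent of everything else. For \eqref{eq:J1} each linear problem reduces the uniform error bound by the factor $3/4$ (Theorem \ref{thm:stop}). For \eqref{eq:J2} four linear problems reduce it by the factor $4/5$ (Theorem \ref{thm:game}). The rate $3/4$ holds for the penalized equations of \cite{PS}, uniformly in $\alpha$ and $\beta$ (Theorem \ref{thm:pen}). It also holds for the continuous time problem itself, with no assumption on the process or on the discontinuities of the payoff (Theorem \ref{thm:cont}). Combined with known solvers for linear systems, the method solves stopping problems and games on any finite chain in time nearly linear in the number of transitions (Theorem \ref{thm:fast}). To our knowledge no such algorithm was known for non-reversible chains. Finally, the dependence on the accuracy cannot be removed, or made polynomial in $\log\log(1/\ve)$, unless $\mathsf{P}=\mathsf{NC}$ (Proposition \ref{prop:parallel}).

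The method lowers a supermartingale majorant step by step, as in the dual approach of Rogers \cite{rogers} and Haugh and Kogan \cite{HK}. The estimate behind one step is related to the prophet inequality of Hill and Kertz \cite{HiKe} for bounded sequences, and the idea of iterating a prophet bound is that of \cite{CG}. The new point is to work at the scale of the current error, and to kill the process at a rate proportional to the drift of the current majorant. The scheme for games maintains approximate complementary slackness, a device we take from scaling algorithms for network flows \cite{GT}.

Section \ref{sec:method} introduces the method for the first class of problems, and Section \ref{sec:games} treats games. Penalized equations are the subject of Section \ref{sec:pen}, and general payoffs in continuous time that of Section \ref{sec:cont}. Section \ref{sec:finite} contains the complexity results. The Appendix states the published results that we use.

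\section{Scaling method}\label{sec:method}

All functions are measurable, and $\|\cdot\|$ is the supremum norm. In this section and the next we assume:

\smallskip
\noindent\textbf{(A1)} $P^n1(x)\to0$ as $n\to\infty$ for every $x\in E$.

\noindent\textbf{(A2)} The function $\sum_{n\ge0}P^n|f|$ is bounded.
\smallskip

Assumption (A1) says that the chain is eventually killed, with no bound on its lifetime. It covers discounted problems, finite horizon problems (with time as a coordinate), and problems that end at an almost surely finite exit time. We write $w^0=\sum_nP^nf$ for the value of never stopping.

\begin{lemma}\label{lem:max}
If $v$ is bounded and $v\le P(v^+)$ on the set $\{v>0\}$, then $v\le0$.
\end{lemma}
\begin{proof}
We have $v^+\le P(v^+)$ everywhere. Hence $v^+\le\|v\|P^n1$ for all $n$, and (A1) applies.
\end{proof}

By a \emph{linear problem} we mean an equation
\begin{equation}\label{eq:lin}
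v=y+p\,Pv
\end{equation}
with given functions $y$ and $p:E\to[0,1]$. It has at most one bounded solution, by Lemma \ref{lem:max}. In this section and the next, $y$ is of the form $(1-p)\varphi$ or $pf+(1-p)\varphi$ with $\varphi$ bounded. A bounded solution then exists: it is the expected payoff of the fixed rule which, in the state $x$, stops with probability $1-p(x)$ and collects $\varphi(x)$.

Let $G:E\to[-\infty,\infty)$ be bounded from above; the value $-\infty$ forbids stopping. Put $\delta_0=\|(G-w^0)^+\|$. The value function $w=\sup_\tau J(\cdot,\tau)$ of \eqref{eq:J1} is the unique bounded solution of
\begin{equation}\label{eq:bellman}
w=\max(G,\,f+Pw),
\end{equation}
and $w^0\le w\le w^0+\delta_0$. For a bounded function $W$ we call
\[
a_W=W-f-PW
\]
its \emph{excess}. We say that $W$ is a \emph{supersolution} if $W\ge G$ and $a_W\ge0$. A supersolution dominates $w$. Indeed, on $\{w>W\}$ we have $w>G$, so $w-W\le P(w-W)$ there and Lemma \ref{lem:max} applies.

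The following step is the basis of all our results.

\begin{prop}\label{prop:step}
Let $W$ be a supersolution with $W-w\le\delta$, where $\delta>0$. Put $a=a_W$ and $S=\{W-G\le\delta/2\}$, and let $u$ be the bounded solution of the linear problem
\begin{equation}\label{eq:u}
u=0\quad\text{on }S,\qquad(\delta+2a)\,u=2a+\delta\,Pu\quad\text{on }E\setminus S.
\end{equation}
Then $W'=W-\frac\delta2u$ is a supersolution and $W'-w\le\frac34\delta$.
\end{prop}
\begin{proof}
Equation \eqref{eq:u} is \eqref{eq:lin} with $p=1_{E\setminus S}\,\delta/(\delta+2a)$ and $y=(1-p)1_{E\setminus S}$. Hence $0\le u\le1$. It can be rewritten as
\begin{equation}\label{eq:u2}
\tfrac\delta2(u-Pu)=a(1-u)\quad\text{on }E\setminus S.
\end{equation}
On $S$ we have $W'=W\ge G$ and $a_{W'}=a+\frac\delta2Pu\ge0$. Off $S$ we have $W'\ge W-\delta/2>G$ and, by \eqref{eq:u2}, $a_{W'}=au\ge0$. Thus $W'$ is a supersolution.

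Let $D=W-w$. By \eqref{eq:bellman}, $D\le W-G$ and $D\le a+PD$. We claim that
\begin{equation}\label{eq:key}
D\le\tfrac\delta2+\delta u.
\end{equation}
Put $v=D-\frac\delta2-\delta u$ and consider a point at which $v>0$. This point is not in $S$, because $D\le\delta/2$ on $S$. Also $u<1/2$ at this point, because $D\le\delta$. Therefore
\[
v-Pv\le(D-PD)-\delta(u-Pu)\le a-2a(1-u)=a(2u-1)\le0.
\]
Lemma \ref{lem:max} gives \eqref{eq:key}. We now have two bounds for $W'-w=D-\frac\delta2u$:
\[
W'-w\le\delta-\tfrac\delta2u\qquad\text{and}\qquad W'-w\le\tfrac\delta2+\tfrac\delta2u.
\]
Their average is $\frac34\delta$.
\end{proof}

The next lemma provides a stopping rule. It also shows that one more linear problem moves all the excess of a supersolution to the points where it nearly touches the payoff, which we shall need for games.

\begin{lemma}\label{lem:sweep}
Let $W$ be a supersolution with $W-w\le\delta$, and let $S=\{W-G\le\delta\}$. The first entry time $\tau_S$ of $S$ is $\delta$-optimal. The bounded solution $\hat W$ of the linear problem
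\[
\hat W=W\quad\text{on }S,\qquad\hat W=f+P\hat W\quad\text{on }E\setminus S
\]
is a supersolution, and $w\le\hat W\le W$.
\end{lemma}
\begin{proof}
Off $S$ we have $w\ge W-\delta>G$. So $w$, $\hat W$ and $J(\cdot,\tau_S)$ all satisfy $v=f+Pv$ off $S$, while $W\ge f+PW$. On $S$ these three functions equal $w$, $W$ and $G$, respectively, and $w\le W\le G+\delta$ there. Lemma \ref{lem:max} yields
\[
w\le\hat W\le W,\qquad\hat W\le J(\cdot,\tau_S)+\delta.
\]
In particular $\tau_S$ is $\delta$-optimal and $\hat W\ge G$. The excess of $\hat W$ vanishes off $S$, and on $S$ it equals $a_W+P(W-\hat W)\ge0$.
\end{proof}

If $\delta_0=0$ then $w=w^0$, and there is nothing to compute. Otherwise we iterate the step.

\begin{thm}\label{thm:stop}
Assume (A1) and (A2). Let $\delta_k=(3/4)^k\delta_0$ and $W_0=w^0+\delta_0$, and let $W_{k+1}$ be obtained from $W_k$ by Proposition \ref{prop:step} with $\delta=\delta_k$. Then
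\[
0\le W_k-w\le(3/4)^k\delta_0\quad\text{on }E,
\]
and the first entry time of $\{W_k-G\le\delta_k\}$ is $\delta_k$-optimal for every starting point. The function $W_k$ is computed from $w^0$ by solving $k$ linear problems.
\end{thm}
\begin{proof}
We have $W_0\ge G$ and $a_{W_0}=\delta_0(1-P1)\ge0$. Also $W_0-w\le\delta_0$, because $w\ge w^0$. The assertions follow by induction from Proposition \ref{prop:step}, and from Lemma \ref{lem:sweep}.
\end{proof}

\begin{remark}
The error $W-w$ is itself the value of a stopping problem, in which waiting costs $a$ per step and stopping costs $W-G$. Equation \eqref{eq:u} tests the following rule: wait for $S$, but give up at a random time, with odds $2a/\delta$ at each step. The function $u$ is the probability of giving up. Where $u$ is small the rule is cheap, so $W$ was already accurate. Where $u$ is large, $W$ is lowered by a fixed fraction of $\delta$.
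\end{remark}

\begin{example}\label{ex:howard}
Policy iteration also solves one linear problem per step, but it has no uniform rate. Let $E=\{0,\dots,n\}$. The chain moves from $i$ to $i-1$ and is killed after visiting $0$. Take $f=0$, $G(0)=1$ and $G(i)=i/(2n)$ for $i\ge1$, so that $w\equiv1$. Starting from the rule that never stops, policy iteration passes to the rule that stops everywhere. It then adds the states $1,2,\dots$ to the continuation set one at a time. The error at the state $n$ is at least $1/2$ during the first $n$ steps.
\end{example}

\section{Stopping games}\label{sec:games}

Let $G\le H$, with $G$ bounded from above and $H$ bounded from below. The value of the game \eqref{eq:J2} is the unique bounded solution of
\begin{equation}\label{eq:isaacs}
w=\min\big(H,\,\max(G,\,f+Pw)\big).
\end{equation}
A solution is obtained by monotone iteration between $w^0-\delta_0$ and $w^0+\delta_0$, where now
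\[
\delta_0=\max\big(\|(G-w^0)^+\|,\ \|(w^0-H)^+\|\big).
\]
Uniqueness follows from Lemma \ref{lem:max}.

\begin{thm}\label{thm:game}
Assume (A1) and (A2), and let $\delta_k=(4/5)^k\delta_0$. By solving $4k$ linear problems one computes from $w^0$ a function $W_k$ such that
\[
\|W_k-w\|\le\delta_k.
\]
The first entry times of $\{W_k-G\le\delta_k\}$ and $\{H-W_k\le\delta_k\}$ are $2\delta_k$-optimal for the maximizer and the minimizer, respectively.
\end{thm}

Proposition \ref{prop:step} does not apply directly. The excess of an approximate solution now takes both signs, and cancellations between its positive and negative parts are not controlled. We therefore keep each part at points where the corresponding constraint is \emph{violated} by a definite amount, and correct one side at a time. For numbers $b\ge c>0$ and a bounded function $W$ consider the conditions
\begin{align*}
\mathrm{L}(b,c):&\qquad W\ge G-b\ \text{ on }E,&&W\le G-c\ \text{ on }\{a_W>0\},\\
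\mathrm{U}(b,c):&\qquad W\le H+b\ \text{ on }E,&&W\ge H+c\ \text{ on }\{a_W<0\}.
\end{align*}
They are exchanged when $(W,f,G,H)$ is replaced by $(-W,-f,-H,-G)$.

\begin{lemma}\label{lem:cs}
If $W$ satisfies $\mathrm{L}(b,c)$ and $\mathrm{U}(b,c)$, then $\|W-w\|\le b$.
\end{lemma}
\begin{proof}
Let $v=w-W-b$ and consider a point at which $v>0$. There $w>W+b\ge G$, so $w\le f+Pw$ by \eqref{eq:isaacs}. Also $W<w\le H$, so $a_W\ge0$. Hence $v\le P(w-W)-b\le Pv$ at this point, and Lemma \ref{lem:max} gives $v\le0$. The other inequality is symmetric.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $W$ satisfy $\mathrm{L}(\delta,\frac34\delta)$ and $\mathrm{U}(b,c)$, where $b-c\ge\delta/5$. By solving two linear problems one computes a function $W'$ that satisfies $\mathrm{L}(\frac45\delta,\frac35\delta)$ and $\mathrm{U}(b,c)$.
\end{lemma}
\begin{proof}
Put
\[
A=\{W\le G-\tfrac34\delta\},\qquad T=\{W\ge H+c\}.
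\]
These sets are disjoint, since $G\le H$. The excess $a_W$ is nonnegative on $A$, nonpositive on $T$, and zero elsewhere. Let $\psi=\max(W,G-\frac45\delta)$ on $A$ and $\psi=-\infty$ off $A$. Then
\begin{equation}\label{eq:psi}
W\le\psi\le W+\tfrac15\delta\qquad\text{and}\qquad\psi\le G-\tfrac34\delta\qquad\text{on }A.
\end{equation}

\textbf{Step 1.} Consider the stopping problem with payoff $\psi$ in which the chain is forced to stop on $T$, with payoff $W$. This is a problem of Section \ref{sec:method} on the space $E\setminus T$, with the restricted kernel and the running reward $f+P(1_TW)$. It satisfies (A1) and (A2). We extend functions on $E\setminus T$ by the values of $W$ on $T$. With this convention, the excess of a function in the auxiliary problem coincides off $T$ with its excess in the game.

Let $W^*$ be the auxiliary value function. On $T\cup A$ we have $W^*\ge W$, and elsewhere both functions have zero excess. So $W^*\ge W$ by Lemma \ref{lem:max}. The function $W^{(0)}=W+\frac15\delta\,1_{E\setminus T}$ dominates $\psi$ by \eqref{eq:psi}, and off $T$ its excess is $a_W+\frac15\delta(1-P1_{E\setminus T})\ge0$. Thus $W^{(0)}$ is a supersolution of the auxiliary problem, and $W^{(0)}-W^*\le\delta/5$.

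Proposition \ref{prop:step} gives a supersolution $W^{(1)}\le W^{(0)}$ with $W^{(1)}-W^*\le\frac3{20}\delta$. We apply Lemma \ref{lem:sweep} to $W^{(1)}$ and call the result $W'$. Then
\begin{equation}\label{eq:sandwich}
W\le W^*\le W'\le W^{(1)}\le W+\tfrac15\delta\,1_{E\setminus T}.
\end{equation}
The excess of $W'$ is nonnegative on the set
\[
S=\{W^{(1)}-\psi\le\tfrac3{20}\delta\}\subset A
\]
and zero off $S\cup T$. On $T$ it equals $a_W-P(W'-W)\le0$.

\textbf{Step 2.} We check the condition $\mathrm{L}$. On $A$ we have $W'\ge W^*\ge\psi\ge G-\frac45\delta$, and off $A$ we have $W'\ge W>G-\frac34\delta$. The set $\{a_{W'}>0\}$ lies in $S$, where by \eqref{eq:psi}
\[
W'\le\psi+\tfrac3{20}\delta\le G-\tfrac34\delta+\tfrac3{20}\delta=G-\tfrac35\delta.
\]

\textbf{Step 3.} We check the condition $\mathrm{U}$. The set $\{a_{W'}<0\}$ lies in $T$, where $W'=W$ and hence $H+c\le W'\le H+b$. Off $T$, \eqref{eq:sandwich} gives $W'<H+c+\delta/5\le H+b$.
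\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:game}]
We may assume that $\delta_0>0$. The function $W_0=w^0$ has zero excess, so it satisfies $\mathrm{L}(\delta_0,\frac34\delta_0)$ and $\mathrm{U}(\delta_0,\frac34\delta_0)$. Suppose that $W_k$ satisfies both conditions with $\delta=\delta_k$ in place of $\delta_0$. Since $\delta-\frac34\delta\ge\delta/5$, Lemma \ref{lem:lift} gives a function that satisfies $\mathrm{L}(\frac45\delta,\frac35\delta)$ and $\mathrm{U}(\delta,\frac34\delta)$. Since $\frac45\delta-\frac35\delta=\delta/5$, we may apply the lemma to this function with the two sides exchanged. The result $W_{k+1}$ satisfies both conditions with the parameters $(\frac45\delta,\frac35\delta)=(\delta_{k+1},\frac34\delta_{k+1})$. Lemma \ref{lem:cs} gives the error bound.

Let $\tau$ be the first entry time of $\{W_k-G\le\delta_k\}$ and let $\sigma$ be any stopping time. Before $\tau$ we have $w>G$, and so $w\le f+Pw$. Optional stopping, which is justified by (A1) and (A2), gives
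\[
w(x)\le\ee^x\Big\{\sum_{n<\tau\wedge\sigma}f(X_n)+w(X_{\tau\wedge\sigma})\Big\}.
\]
As $w\le H$ everywhere and $w\le G+2\delta_k$ at time $\tau$, it follows that $J(x,\tau,\sigma)\ge w(x)-2\delta_k$. The argument for the minimizer is the same.
\end{proof}

\section{Penalized equations}\label{sec:pen}

We turn to the functional \eqref{eq:J3}. Functions in this section are defined on the time-state space and are universally measurable. For a bounded rate $q\ge0$ put
\begin{equation}\label{eq:FK}
R_qy(s,x)=\ee^x\Big\{\int_0^{\tau_\lo}\exp\Big(-\alpha t-\int_0^tq(s+r,X(r))\,dr\Big)\,y(s+t,X(t))\,dt\Big\}.
\end{equation}
If $0\le q\le\beta$, then $z=R_qy$ is the unique bounded solution of
\begin{equation}\label{eq:resolvent}
z=R_\beta\big(y+(\beta-q)z\big).
\end{equation}
This is the resolvent identity; compare \cite[Lemma 2.1]{PS}. Let $w^0(s,x)=J(s,x,\infty)$. The penalized equation of \cite{PS} reads
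\begin{equation}\label{eq:pen}
w^\beta=w^0+\beta R_0\big((G-w^\beta)^+\big).
\end{equation}
The kernel $Q=\beta R_\beta$ satisfies (A1), because $Q1\le\beta/(\alpha+\beta)$.

\begin{thm}\label{thm:pen}
Let $W_k$ be the functions of Theorem \ref{thm:stop} for the kernel $Q$, zero running reward and the payoff $G-w^0$. Then, for all $\alpha,\beta>0$,
\[
0\le w^0+QW_k-w^\beta\le(3/4)^k\,\|(G-w^0)^+\|.
\]
Given $w^0$, the function $QW_k$ is computed from $k+1$ expectations of the form \eqref{eq:FK}, with rates $0\le q\le\beta$.
\end{thm}
\begin{proof}
By \eqref{eq:resolvent} with $q=0$, a bounded function $z$ solves $z=\beta R_0((G-w^0-z)^+)$ if and only if $z=Q\max(G-w^0,z)$. The latter equation has exactly one bounded solution, namely $z=QV$ with $V=\max(G-w^0,QV)$. Hence $w^\beta=w^0+QV$, and the estimate follows from Theorem \ref{thm:stop}.

If $v=y+p\,Qv$, then $z=Qv$ solves $z=R_\beta(\beta y+\beta pz)$. By \eqref{eq:resolvent}, $z=R_{\beta(1-p)}(\beta y)$, and then $v=y+pz$. So one expectation \eqref{eq:FK} gives both $u$ and $Qu$ in \eqref{eq:u}. These determine $W_{k+1}$ and $QW_{k+1}$ from $W_k$ and $QW_k$. One further expectation gives $QW_0=\delta_0Q1$.
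\end{proof}

\begin{remark}
The contraction used in \cite{PS} guarantees accuracy $\ve$ after a number of steps of order $(1+\beta/\alpha)\log(1/\ve)$. Theorem \ref{thm:pen} removes the factor $1+\beta/\alpha$. The same reduction applies to the penalized equation for games (see \cite{stettner}), in which $(G-w^\beta)^+$ is replaced by $(G-w^\beta)^+-(w^\beta-\bar G)^+$ with $\bar G\ge G$. It leads to \eqref{eq:isaacs} for the kernel $Q$, so Theorem \ref{thm:game} gives a rate that is again independent of $\alpha$ and $\beta$.
\end{remark}

\section{Stopping with arbitrary discontinuities}\label{sec:cont}

For general payoffs the functions $w^\beta$ need not converge to the value function. If $X$ is a real Brownian motion, $\lo=\mathbb{R}$, $f=0$ and $G=1_{\{0\}}$, then $w^\beta=0$ for all $\beta$, while $w(x)=e^{-\sqrt{2\alpha}|x|}$. The limit $\beta\to\infty$ for discontinuous payoffs is studied in \cite{PS} and, recently, in \cite{poisson}. We show that the scaling method needs no penalization and has no such restriction.

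Consider a filtered probability space that satisfies the usual conditions, and an optional process $Z$ with $0\le Z\le1$. We assume that $Z_t=Z_1$ for $t\ge1$. A deterministic change of time brings any horizon $[0,T]$, $T\le\infty$, to this form. Let $Y$ be the Snell envelope of $Z$ (see the Appendix). Inequalities between processes are understood up to evanescent sets, and we write $t\in S$ for $(t,\omega)\in S$.

Call $W$ a \emph{supersolution} if it is an optional strong supermartingale with $Z\le W\le1$ and $W=Z$ on $(1,\infty)$. Then $W\ge Y$. Let $W=M-K$ be its Mertens decomposition; the increasing process $K$ takes the place of the accumulated excess. For $\delta>0$ define
\[
S=\{W-Z\le\delta/2\},\qquad K^S_t=\inf\{K_s:\ s\ge t,\ s\in S\}.
\]
The set $S$ is optional and contains $(1,\infty)$. If $\tau_t=\inf\{s\ge t:s\in S\}$, then $K^S_t$ equals $K_{\tau_t}$ when $\tau_t\in S$, and the right limit $K_{\tau_t+}$ otherwise. In particular $K^S$ is a measurable process. Let $u$ be the optional process with values in $[0,1]$ such that
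\begin{equation}\label{eq:ucont}
u_\sigma=\ee\Big\{1-\exp\Big(-\frac2\delta\,(K^S_\sigma-K_\sigma)\Big)\,\Big|\,\ef_\sigma\Big\}
\end{equation}
for all bounded stopping times $\sigma$, that is, the optional projection of the expression in braces. This is a Feynman--Kac expectation up to the hitting time of a given set, and it involves no optimization. Put
\[
\mathcal{S}_\delta W=W-\tfrac\delta2\,u.
\]

\begin{thm}\label{thm:cont}
Let $W^0=1$ on $[0,1]$ and $W^0=Z$ on $(1,\infty)$. Let $W^{k+1}=\mathcal{S}_{\delta_k}W^k$ with $\delta_k=(3/4)^k$. Then every $W^k$ is a supersolution and
\[
0\le W^k-Y\le(3/4)^k.
\]
\end{thm}

The maximum principle used for \eqref{eq:key} is replaced by the following lemma.

\begin{lemma}\label{lem:cont}
Let $W$ be a supersolution such that $D=W-Y\le\delta$. Let $\sigma\le\tau$ be bounded stopping times with $\tau\in S$ a.s., and put $\Delta=K_\tau-K_\sigma$. Then
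\[
D_\sigma\le\tfrac\delta2+\delta\,\ee\big\{1-e^{-2\Delta/\delta}\,\big|\,\ef_\sigma\big\}.
\]
\end{lemma}
\begin{proof}
Fix $c>0$. We want to stop just before $K-K_\sigma$ exceeds $c$. The set
\[
B=\{t>\sigma:\ K_t-K_\sigma>c\}
\]
is predictable. Let $\rho$ be its d\'ebut, and let $\rho'=\rho$ if $\rho\in B$ and $\rho'=\infty$ otherwise. The graph of $\rho'$ is the predictable set $B\cap[0,\rho]$, and $\rho'>\sigma$. Hence there are stopping times $\rho'_n<\rho'$ that increase to $\rho'$. Put
\[
\theta_n=\tau\wedge\rho\wedge(\rho'_n\vee\sigma).
\]
Then $\sigma\le\theta_n\le\tau$ and $\theta_n\notin B$, so $K_{\theta_n}-K_\sigma\le\Delta\wedge c$. On the event $\{\Delta\le c\}$ we have $\tau\notin B$. Since $K$ is nondecreasing, this gives $\tau\le\rho$ and $\tau<\rho'$. Therefore $\theta_n=\tau$ for large $n$ on this event, and $D_\tau\le W_\tau-Z_\tau\le\delta/2$.

The process $D+K=M-Y$ is a strong submartingale, so
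\[
D_\sigma\le\ee\{D_{\theta_n}+K_{\theta_n}-K_\sigma\,|\,\ef_\sigma\}.
\]
The variables under the expectation are bounded by $\delta+c$. Fatou's lemma yields
\[
D_\sigma\le\ee\big\{\tfrac\delta2+\tfrac\delta2\ind{\Delta>c}+\Delta\wedge c\,\big|\,\ef_\sigma\big\}.
\]
Now integrate with respect to $c$ against the density $\frac2\delta e^{-2c/\delta}$. Each of the last two terms in braces integrates to $\frac\delta2(1-e^{-2\Delta/\delta})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cont}]
The process $W^0$ has nonincreasing paths, so it is a supersolution, and $W^0-Y\le1$. It suffices to show that if $W$ is a supersolution with $W-Y\le\delta$, then $W'=\mathcal{S}_\delta W$ is a supersolution with $W'-Y\le\frac34\delta$.

\textbf{Step 1.} On $S$ we have $K^S=K$. Since $S$ is optional, $u=0$ and $W'=W$ on $S$. Off $S$ we have $W'\ge W-\delta/2>Z$. The function
\[
(k,l)\mapsto k+\tfrac\delta2\big(1-e^{-2(l-k)/\delta}\big),\qquad k\le l,
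\]
is nondecreasing in each variable. Let $N_t$ be its value at $(K_t,K^S_t)$. Both $K$ and $K^S$ are nondecreasing, and hence so is $N$. For bounded stopping times $\sigma$ we have $W'_\sigma=M_\sigma-\ee\{N_\sigma\,|\,\ef_\sigma\}$. It follows that $W'$ is a strong supermartingale, and thus a supersolution.

\textbf{Step 2.} Let $\sigma\le1$ be a stopping time, so that $\tau_\sigma\le1$. By the section theorem there is a stopping time $\tau^n$, finite with probability at least $1-2^{-n}$, whose graph lies in $S\cap[\tau_\sigma,\tau_\sigma+1/n)$. Redefine $\tau^n$ as $\tau_\sigma$ on the event $\{\tau_\sigma\in S\}$, and as $2$ where it is still infinite. Then $\sigma\le\tau^n\le2$ and $\tau^n\in S$. By the Borel--Cantelli lemma, $K_{\tau^n}\to K^S_\sigma$ a.s. Lemma \ref{lem:cont} and dominated convergence give
\[
W_\sigma-Y_\sigma\le\tfrac\delta2+\delta u_\sigma.
\]
As $W=Y$ on $(1,\infty)$, the section theorem shows that $W-Y\le\frac\delta2+\delta u$ up to an evanescent set. Averaging this with $W-Y\le\delta$ gives $W-Y\le\frac34\delta+\frac\delta2u$, which is the assertion.
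\end{proof}

\begin{cor}
Let $f,G,H$ in \eqref{eq:J3} be bounded Borel functions. For every $(s,x)$, $k$ steps of the scaling method under $\prob^x$ determine $\sup_\tau J(s,x,\tau)$ with an error of at most
\[
2\big(\|f\|/\alpha+\|G\|\vee\|H\|\big)\,(3/4)^k.
\]
\end{cor}
\begin{proof}
The expression in braces in \eqref{eq:J3}, regarded as a process in $\tau\in[0,\infty]$, is optional and bounded in absolute value by $\|f\|/\alpha+\|G\|\vee\|H\|$. Rescale it to take values in $[0,1]$ and apply Theorem \ref{thm:cont}.
\end{proof}

The other functionals of \cite{PS}, with a finite or an infinite horizon, are covered in the same way. Neither the Feller property nor any regularity of $\partial\lo$ is used. The approximations in this section are processes, and we make no claim about continuity of the value function, which fails in this generality.

\section{Finite state space}\label{sec:finite}

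Let $E$ have $n$ elements and let $P$ have $m$ nonzero entries. Let $\kappa$ be a given upper bound for the expected lifetime $\|\sum_jP^j1\|$. For a discount factor $\gamma<1$ one can take $\kappa=1/(1-\gamma)$. We assume that $|f|\le1$, $G\le1$ and $H\ge-1$. The case $H=\infty$ is the stopping problem \eqref{eq:J1}.

\begin{thm}\label{thm:fast}
There are an absolute constant $c$ and a randomized algorithm which, for $\ve\in(0,1/2)$, returns a vector $W$ with $\|W-w\|\le\ve$, where $w$ solves \eqref{eq:isaacs}. Its expected number of arithmetic operations is
\[
O\big((m+n)\log^c(n\kappa/\ve)\big).
\]
\end{thm}
\begin{proof}
We run the scheme of Section \ref{sec:games} and solve the linear problems approximately, by Proposition \ref{prop:solver}. Each of them has the form $v=y+P'v$ with $0\le P'\le P$ entrywise. So a vector with residual at most $\eta$ is within $\kappa\eta$ of the exact solution. Likewise, a change of $f$ by at most $\eta$ changes the functional \eqref{eq:J2}, and hence $w$, by at most $\kappa\eta$.

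\textbf{Step 1.} We give an approximate version of Proposition \ref{prop:step}. Write \eqref{eq:u} as $u=y+p\,Pu$ and put $\eta=1/(20\kappa)$. Solve this equation with $y-\eta$ in place of $y$ and with residual at most $\eta$. The result $v$ satisfies
\[
y-2\eta\le v-p\,Pv\le y,
\]
and so $u-\frac1{10}\le v\le u$. Let $\tilde u=v^+$. Then $0\le\tilde u\le u$ and, since $y\ge0$, also $\tilde u\le y+p\,P\tilde u$. Thus $\tilde u=0$ on $S$, and $\frac\delta2(\tilde u-P\tilde u)\le a(1-\tilde u)$ off $S$. As before, $W-\frac\delta2\tilde u$ is a supersolution. It exceeds the value function by at most $\frac34\delta+\frac1{20}\delta=\frac45\delta$. Since $(4/5)^2<3/4$, two such steps give the function $W^{(1)}$ required in Lemma \ref{lem:lift}.

\textbf{Step 2.} Let $\hat W$ be the exact solution of the second linear problem in Lemma \ref{lem:lift}, and let $\eta_1>0$. Compute $\hat W$ with error at most $\eta_1/2$, add $\eta_1/2$, and take the minimum with $W^{(1)}$. The resulting function $W'$ satisfies
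\[
\hat W\le W'\le\min(W^{(1)},\hat W+\eta_1),
\]
and it coincides with $W^{(1)}$ on $S\cup T$. Hence \eqref{eq:sandwich} holds for $W'$. Its excess is at least that of $W^{(1)}$ on $S$, so it is nonnegative there, and it is nonpositive on $T$ as before. Off $S\cup T$ the excess is at most $\eta_1$ in absolute value, because that of $\hat W$ vanishes. We add this small part of the excess to $f$. For the modified running reward the excess of $W'$ is zero off $S\cup T$, and Steps 2 and 3 in the proof of Lemma \ref{lem:lift} apply without change.

\textbf{Step 3.} Compute $w^0$ with residual at most $\eta_1$, and add the residual to $f$, so that the computed vector is exact for the modified reward. If $\eta_1\le1$, then $\delta_0\le2\kappa+1$, and we may start the scheme from this upper bound. Choose $k=O(\log(\kappa/\ve))$ with $(4/5)^k(2\kappa+1)\le\ve/2$, and put $\eta_1=\ve/(2\kappa(2k+1))$. After $k$ rounds, Lemma \ref{lem:cs} shows that the result is within $\ve/2$ of the value of a game whose running reward differs from $f$ by at most $(2k+1)\eta_1$. So it is within $\ve$ of $w$. We have solved $6k+1$ linear problems, with data and inverse tolerances bounded by a polynomial in $\kappa/\ve$. The remaining work is $O(m+n)$ per linear problem.
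\end{proof}

\begin{remark}
Let $M$ be a nonsingular M-matrix. Consider the complementarity problem of finding $l\le x\le h$ such that $(Mx-q)_i\ge0$ unless $x_i=h_i$, and $(Mx-q)_i\le0$ unless $x_i=l_i$. Put $v=M^{-1}1>0$. The substitution
\[
w_i=\frac{x_i}{v_i},\qquad f_i=\frac{q_i}{M_{ii}v_i},\qquad P_{ij}=-\frac{M_{ij}v_j}{M_{ii}v_i}\ \ (i\ne j),\qquad P_{ii}=0
\]
turns it into \eqref{eq:isaacs}, with $P1<1$. Every linear problem of the method then becomes a system whose matrix is a principal submatrix of $M$ plus a nonnegative diagonal. This includes the quadratic programs of \cite{vladu}, for which the factor $n^{1/3}$ in the number of linear systems disappears. It also includes monotone discretizations of elliptic and parabolic problems with one or two obstacles. For these the number of linear systems does not depend on the mesh, the dimension or the coefficients.
\end{remark}

We close by showing that the dependence on $\log(1/\ve)$ is inherent.

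\begin{prop}\label{prop:parallel}
Let $f=0$, and let the rational data $P,G,H$ be given by $N$ bits.
\begin{enumerate}
\item The value $w$ can be computed with error $2^{-k}$ by uniform Boolean circuits of size polynomial in $N+k$ and depth $k\log^{O(1)}(N+k)$.
\item The evaluation of a layered Boolean circuit of depth $k$ with gates of fan-in two reduces, in logarithmic space, to computing the value of a stopping problem with error $8^{-k}/3$. In particular, approximation with error $2^{-k}$, where $k$ is given in unary, is $\mathsf{P}$-hard.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Here $w^0=0$ and $\delta_0\le1$, so $O(k)$ rounds suffice. By Cramer's rule we may take $\kappa=2^{N^{O(1)}}$. Follow the proof of Theorem \ref{thm:fast}, but solve each linear system exactly in polylogarithmic depth \cite{berkowitz}, and round the solution to $(N+k)^{O(1)}$ bits. This meets the required tolerances and keeps all numbers of polynomial length.

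(2) Put $s_j=8^{-j}$, $c_0=0$ and $c_j=c_{j-1}+s_{j-1}/2$. For each gate $g$ in layer $j$ and each $b\in\{0,1\}$ we construct a state $(g,b)$ with
\[
w(g,b)=c_j+s_j\ind{g=b},
\]
where $g$ also denotes the value of the gate. For an input $g$, the state $(g,b)$ has payoff $\ind{g=b}$ and the chain is killed after it.

Let $g$ be in layer $j\ge1$, with inputs $g'$ and $g''$. For each pair $(b',b'')$ introduce a state $(g,b',b'')$ with payoff $c_j$, from which the chain moves to $(g',b')$ or $(g'',b'')$ with equal probabilities. By \eqref{eq:bellman},
\[
w(g,b',b'')=c_j+\tfrac12s_{j-1}\ind{g'=b',\ g''=b''}.
\]
The state $(g,b)$ has payoff $0$, and the chain leaves it by drawing a pair $(b',b'')$ uniformly. If the gate maps this pair to $b$, the chain moves to $(g,b',b'')$. Otherwise it moves to a terminal state with payoff $c_j$. Exactly one pair is the true input of $g$, so $w(g,b)=c_j+\frac18s_{j-1}\ind{g=b}$, as required. The circuit value problem for layered circuits is $\mathsf{P}$-complete \cite{GHR}.
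\end{proof}

Consequently, unless $\mathsf{P}=\mathsf{NC}$, no method can reach accuracy $2^{-k}$ with $\log^{O(1)}(N+k)$ linear problems of polynomial bit size and $\mathsf{NC}$ computations between them. We do not claim that the constants $3/4$ and $4/5$ are the best possible.

\appendix

\section{Strong supermartingales and linear solvers}

A bounded optional process $W$ is a \emph{strong supermartingale} if $W_\sigma\ge\ee\{W_\tau\,|\,\ef_\sigma\}$ for all bounded stopping times $\sigma\le\tau$. Its paths need not be right-continuous.

\begin{prop}[\cite{mertens}, \cite{elkaroui}, {\cite[Appendix 1]{DM}}]
Assume the usual conditions.
\begin{enumerate}
\item For every bounded nonnegative optional process $Z$ there is a smallest optional strong supermartingale $Y\ge Z$, the Snell envelope. It satisfies $\ee\{Y_0\}=\sup_\tau\ee\{Z_\tau\}$.
\item Every bounded optional strong supermartingale can be written as $M-K$. Here $M$ is a uniformly integrable c\`adl\`ag martingale, and $K$ is an integrable, predictable, nondecreasing process with $K_0=0$, not necessarily right-continuous.
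\end{enumerate}
\end{prop}

We also use two standard facts from \cite[Chapter IV]{DM}. The first is the section theorem: an optional set contains the graph of a stopping time that is finite with probability arbitrarily close to that of the projection of the set. The second is that a positive stopping time with a predictable graph is the increasing limit of strictly smaller stopping times.

\begin{prop}[\cite{CKK}, \cite{AJSS}]\label{prop:solver}
There is an absolute constant $c$ with the following property. Let $P'$ be a substochastic $n\times n$ matrix with at most $m$ nonzero entries and $\|\sum_j(P')^j1\|\le\kappa$. Given $y$ and $\eta\in(0,1/2)$, a randomized algorithm finds $v$ with $\|v-y-P'v\|\le\eta\|y\|$ in an expected number $O((m+n)\log^c(n\kappa/\eta))$ of arithmetic operations.
\end{prop}

The cited papers state this for Euclidean norms and with high probability. Passing to the supremum norm changes $\kappa$ and $\eta$ by factors polynomial in $n$. The residual can be checked in $O(m+n)$ operations, so an unsuccessful run can be detected and repeated.

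\end{document}
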